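\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}[theorem]

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\divi}{div}

\begin{document}

\title[Effective bounds for singularities]{Approximate places and effective bounds for singularities of linear systems and fibrations}
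\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find explicit constants, in every dimension, for two boundedness theorems of Birkar. The first bounds the log canonical thresholds of a very ample linear system on an $\eps$-log canonical pair. The second bounds the singularities on the base of a log Calabi--Yau fibration, as in the conjecture of McKernan and Shokurov. In a fixed dimension both bounds are polynomial in $\eps$ and in the degree of a polarization. The proof trades a log canonical place for an approximate one of bounded multiplicity, and does not use the theory of complements.
\end{abstract}

\maketitle

\section{Introduction}

Many boundedness theorems in birational geometry assert that a constant exists without giving its value. A central example is the following step in Birkar's proof of the Borisov--Alexeev--Borisov (BAB) conjecture.

\begin{theorem*}[\cite{Bir21}, Theorem 1.8]
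For all $d$, $r$ and $\eps>0$ there is a $\tau>0$ with the following property. Let $(X,B)$ be a projective $\eps$-lc pair of dimension $d$, and let $A$ be very ample with $A^d\leq r$ and $A-B$ pseudo-effective. Then $(X,B+\tau M)$ is lc for every effective $M\sim_\R A$.
\end{theorem*}

Birkar starts from a divisor computing the threshold. He shows that it is a log canonical place of a pair in a bounded family, and then reduces to a toric problem. The bounded family comes from the boundedness of complements \cite{Bir19}, which rests on arguments by contradiction and on Noetherian induction. The proof therefore gives no value for $\tau$.

The same is true of a relative statement. Let $f:X\to Z$ be a fibration with $(X,B)$ $\eps$-lc and $K_X+B\sim_\R0$ over $Z$. For a prime divisor $D$ over $Z$, let $\delta(D)$ be the log canonical threshold of the fibre over the generic point of $D$, so that $1-\delta(D)$ is the coefficient of $D$ in the discriminant of the canonical bundle formula. McKernan and Shokurov conjectured that $\delta(D)$ is bounded away from $0$ when $f$ is of Fano type. Birkar \cite{Bir23} proved this, along with a version for polarized log Calabi--Yau fibres, again without a value for the bound.

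We give explicit bounds for both problems in all dimensions. In the second, the bound depends on the degree of a very ample divisor on the general fibre.

\subsection{Trading Exactness for Uniformity}

Our strategy resembles that of Simmons and Towsner \cite{ST}, who extract bounds from ultraproduct proofs in commutative and differential algebra. A nonconstructive proof often passes through an exact object, such as the last ideal in an ascending chain, whose complexity cannot be bounded. They replace it by an object that is exact only up to a tolerance. The weaker object does admit a uniform bound, and the tolerance is read off from what the rest of the proof requires.

Here the exact object is a log canonical place: a valuation of log discrepancy $0$. In a family over a curve with parameter $t$, such a valuation $v$ can have arbitrarily large multiplicity $v(t)$, even when the fibres are lines. The approximate statement is:
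\begin{quote}
For every $\eps>0$ there is an $R$, depending only on $\eps$ and on discrete data of the general fibre, such that some integer-valued $v$ has $0<v(t)\leq R$ and log discrepancy less than $\eps$.
\end{quote}
This is all that the two theorems need.

We construct $v$ one coordinate at a time. Fixing the first coordinate introduces an error, and the later stages multiply that error by their own bound on the multiplicity. So the tolerance for the first coordinate is chosen as a function of the bound for the remaining ones. We do not apply the functional interpretation of \cite{ST} to Birkar's proofs. Our argument is different from his.

\subsection{Earlier bounds and borrowed ideas}

Explicit constants were known in low dimension and in the toric case. For linear systems, see Jiang and Zou \cite{JZ} for surfaces and Ambro \cite{Amb} for toric varieties. For fibrations of relative dimension one, sharp bounds are due to Han, Jiang and Luo \cite{HJL} and to B.~Chen \cite{Ch1}. Mori and Prokhorov \cite{MP} bounded the multiple fibres of terminal threefold del Pezzo fibrations. Toric fibrations were treated by Alexeev and Borisov \cite{AB} and by Birkar and Y.~Chen \cite{BC}, and B.~Chen \cite{Ch2} gave an explicit bound of order $\eps^{2^d}$ in relative dimension $d$. We know of no earlier explicit bound for either problem that holds in all dimensions without a toric hypothesis.

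Several of our ingredients are standard. Diophantine approximation is the main tool in the toric papers. Birkar \cite{Bir23} also works with towers of families of curves. Viewing log discrepancies as a function on a Berkovich space follows \cite{MN}. Lemma \ref{lem:vanishing} starts from the proof of the Koll\'ar--Shokurov connectedness theorem \cite[Theorem 5.48]{KM}. The new point is that this proof, combined with the Cayley--Hamilton theorem, controls how fast the log discrepancy can grow when one coordinate is moved (Lemma \ref{lem:radius}).

\subsection{Outline of the paper}

The bounds are first expressed through the functions listed in Table \ref{tab}, and are evaluated at the end.

\begin{table}[h]
\caption{The bounding functions}\label{tab}
\begin{tabular}{llll}
\hline
Function & What it bounds & Defined in & Evaluated in\\
\hline
$\mathfrak{r}_d$ & multiplicities & Notation \ref{not:r} & Lemma \ref{lem:closed}\\
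$\mathfrak{t}_d$ & thresholds & Notation \ref{not:r} & Lemma \ref{lem:closed}\\
$\mathfrak{c}$ & numbers of sections & Notation \ref{not:c} & Corollary \ref{cor:explicit}\\
\hline
\end{tabular}
\end{table}

Section \ref{sec:families} introduces the families we work with. Section \ref{sec:vanishing} proves the estimates for a single coordinate, and Section \ref{sec:places} iterates them to produce approximate places. Section \ref{sec:applications} gives the two applications. With the constants of Section \ref{sec:size}, Theorems \ref{thm:fibration} and \ref{thm:linear} read as follows.

\begin{theorem*}
Let $f:X\to Z$ be a contraction of relative dimension $d\geq1$, with $(X,B)$ $\eps$-lc and $K_X+B\sim_\R0$ over $Z$. Suppose that some divisor on $X$ is very ample over a dense open subset of $Z$, with degree at most $r$ on the general fibre. Then every prime divisor $D$ over $Z$ satisfies
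\[\delta(D)\geq\left(\frac{\eps}{2^{3d+2}r^3}\right)^{2^d}.\]
\end{theorem*}

\begin{theorem*}
Let $(X,B)$ be a projective $\eps$-lc pair of dimension $d\geq1$, and let $A$ be very ample with $A^d\leq r$ and $B\cdot A^{d-1}\leq r$. Then $(X,B+\tau M)$ is lc for every effective $M\sim_\R A$, where
\[\tau=\left(\frac{\eps}{(2dr)^{6d+3}}\right)^{2^d}.\]
\end{theorem*}

If $A-B$ is pseudo-effective then $B\cdot A^{d-1}\leq r$, so the second statement contains the theorem quoted at the start. Neither statement restricts the coefficients or the support of $B$, and $X$ may be singular.

We do not claim that the exponent $2^d$ is optimal. For fibrations, Example \ref{ex} shows that it cannot be less than $d+1$. We also do not make the BAB theorem itself effective; see Remark \ref{rem:fano}. The published results used in the proofs are stated in Appendix \ref{app}.

\section{Families over a Curve}\label{sec:families}

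We work over $\C$ and use the terminology of \cite{KM}. Boundaries have real coefficients. A pair is \emph{$\eps$-lc} if every prime divisor on or over it has log discrepancy at least $\eps$. Throughout, $0<\eps\leq1$.

By a \emph{valuation} on $Y$ we mean $v=k\ord_E$, where $k$ is a positive integer and $E$ is a prime divisor over a component of $Y$. We write $a_\Delta(v)$ for $k$ times the log discrepancy of $E$ with respect to $(Y,\Delta)$. The divisor $\Delta$ need not be effective.

\subsection{Bounded Families}

Let $Z$ be a smooth curve and let $t$ be a regular function on $Z$ whose only zero is a simple zero at a point $0$. We shrink $Z$ around $0$ whenever convenient. A divisor is \emph{vertical} if it lies over $0$ and \emph{horizontal} if it dominates $Z$.

\begin{definition}\label{def:family}
A \emph{family of relative dimension $d$} consists of a projective morphism $f:Y\to Z$, an $\R$-divisor $\Delta$ and a Cartier divisor $H$ on $Y$. Here $Y$ is smooth of pure dimension $d+1$, possibly disconnected, and every component dominates $Z$. Writing $T=f^*(0)$, we require:
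\begin{enumerate}
\item[(F1)] $\Supp\Delta\cup\Supp T$ has simple normal crossings. The horizontal coefficients of $\Delta$ are less than $1$. The vertical coefficients are at most $1$, and at least one equals $1$.
\item[(F2)] $H$ is base point free over $Z$, and $H-(K_Y+\Delta)$ is nef and big over $Z$.
\end{enumerate}
The family is \emph{bounded by} a positive integer $C$ if there are morphisms $x_1,\ldots,x_d:Y\to\PP^1$ such that:
\begin{enumerate}
\item[(F3)] The map $(f,x_1,\ldots,x_d)$ is generically finite on every component of $Y$. For each $0\leq j\leq d$, a general fibre $V$ of $(f,x_1,\ldots,x_j)$ satisfies
\[h^0\bigl(V,(H-\lfloor\Delta\rfloor)|_V\bigr)\leq C.\]
\end{enumerate}
\end{definition}

Condition (F3) concerns only the general fibre of $f$. Nothing is assumed about the complexity of $T$.

\begin{notation}
We write $E_i$ for the components of $\Supp\Delta\cup\Supp T$, and put $a_i=a_\Delta(\ord_{E_i})$ and $m_i=\ord_{E_i}(t)$. Thus $a_i\geq0$, and $m_i>0$ exactly when $E_i$ is vertical.
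\end{notation}

For $e\geq1$, let $Z_e\to Z$ be the cover $s^e=t$. Let $Y_e$ be a log resolution of $Y\times_ZZ_e$ that is an isomorphism away from $s=0$. On $Y_e$ we pull back $H$ and the $x_j$, and we define $\Delta_e$ by pulling back $K_Y+\Delta$. By Facts \ref{fact:monomial} and \ref{fact:cover}, this is again a family bounded by $C$, now with parameter $s$.

The model $Y_e$ may be blown up further over $s=0$. In particular, we may assume that any finitely many given vertical divisors over $Y_e$ appear on it. We may also assume that any finitely many given functions $(x_1-\beta)/s^l$, with $\beta\in\C[s,s^{-1}]$ and $l\in\Z$, are morphisms to $\PP^1$.

\subsection{Places and Discs}

Assume $d\geq1$ and write $x=x_1$. A \emph{place} is a vertical prime divisor over some $Y_e$ with log discrepancy $0$. Places exist by (F1). By Fact \ref{fact:cover}, a divisor lying above or below a place under base change is again a place.

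\begin{definition}
A \emph{disc} is a pair $(\beta,\rho)$, where $\beta$ is a finite sum of terms $c\,t^\gamma$ with $c\in\C$ and $\gamma\in\Q$, and where $\rho\in\Q$. Suppose $\beta$ is defined on $Z_e$. A vertical divisor $E$ over $Y_e$ \emph{lies over} $(\beta,\rho)$ if $(x-\beta)^k/t^{k\rho}$ restricts to a nonconstant rational function on $E$, for some positive integer $k$ with $k\rho\in\Z$.
\end{definition}

This property passes up and down under base change, as long as $\beta$ remains defined. It is unchanged if we delete from $\beta$ the terms of exponent at least $\rho$, since that only adds a constant to the residue of $(x-\beta)/t^\rho$.

If $E$ lies over $(\beta,\rho)$ and $w=\ord_E/\ord_E(t)$, then
\begin{equation}\label{eq:gauss}
w\Bigl(\sum_jc_j(x-\beta)^j\Bigr)=\min_j\bigl(w(c_j)+j\rho\bigr)
\end{equation}
for every finite sum with $j\in\Z$ and $c_j\in\C(Z_e)$. Indeed, a cancellation among the terms of least value would make the nonconstant residue algebraic over $\C$.

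\begin{lemma}\label{lem:disc}
Some place lies over a disc.
\end{lemma}
\begin{proof}
Let $E$ be a place and let $K_\infty=\bigcup_e\C(Z_e)$. Extend $\ord_E/\ord_E(t)$ to a valuation $w$ on the compositum of $K_\infty$ with the function field of the component containing $E$. The residue field of $w$ has transcendence degree $d$ over $\C$, and the compositum has transcendence degree $d-1$ over $K_\infty(x)$. So the residue field of $w$ on $K_\infty(x)$ is transcendental over $\C$.

By Fact \ref{fact:disc}, there is a disc $(\beta,\rho)$ such that $(x-\beta)/t^\rho$ has transcendental residue. Restricting $w$ to $Y_e$, for $e$ sufficiently divisible, gives the required place.
\end{proof}

\section{Bounds for a Single Coordinate}\label{sec:vanishing}

In this section we fix a family bounded by $C$, with $d\geq1$.

\subsection{A Module with Few Generators}

\begin{notation}
For real $\lambda\geq0$, let $S_\lambda$ be the union of the vertical $E_i$ with $a_i\leq\lambda m_i$.
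\end{notation}

\begin{lemma}[Based on the proof of \cite{KM}, Theorem 5.48]\label{lem:vanishing}
Let $\lambda\geq0$.
\begin{enumerate}
\item $S_\lambda$ has at most $C$ connected components.
\item Let $E$ be a component of $T$ with log discrepancy $0$, and let $S$ be the connected component of $S_\lambda$ containing it. If a rational function $u$ is regular in a neighbourhood of $S$, then there is a monic polynomial $P$ of degree $C$ over $\OO_{Z,0}$ with
\[\ord_EP(u)>\lambda\ord_E(t).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\lfloor\Delta+\lambda T\rfloor=D^+-D^-$, where $D^+$ and $D^-$ are effective with no common component. The coefficient of $E_i$ in $\Delta+\lambda T$ is $1-a_i+\lambda m_i$. Hence $\Supp D^+=S_\lambda$, by (F1).

The divisor $T$ is numerically trivial over $Z$. So (F2) and Fact \ref{fact:KV} give $R^1f_*\OO_Y(H+D^--D^+)=0$, and the restriction map
\[f_*\OO_Y(H+D^-)_0\longrightarrow\mathcal{M}:=H^0\bigl(D^+,\OO_{D^+}(H+D^-)\bigr)\]
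is surjective. The source is a free $\OO_{Z,0}$-module. On a general fibre of $f$ we have $D^-=-\lfloor\Delta\rfloor$, so its rank is at most $C$ by (F3). Thus $\mathcal{M}$ is generated by $C$ elements.

Now $\mathcal{M}$ is the direct sum of modules $\mathcal{M}_S$, one for each connected component $S$ of $S_\lambda$. Given a component $E$ of $S$, choose a section $\sigma$ of $H$ that does not vanish identically on $E$. Since $E$ is not a component of $D^-$, the section $\sigma$ generates $\OO_Y(H+D^-)$ at the generic point of $E$. In particular $\mathcal{M}_S\neq0$. By Nakayama's lemma, each $\mathcal{M}_S$ contributes at least $1$ to $\dim_\C\mathcal{M}/t\mathcal{M}\leq C$. This proves (1).

In (2), multiplication by $u$ is an $\OO_{Z,0}$-linear endomorphism of $\mathcal{M}_S$, and $\mathcal{M}_S$ is generated by $C$ elements. By the Cayley--Hamilton theorem, $P(u)\mathcal{M}_S=0$ for some monic $P$ of degree $C$. Applying this to the image of $\sigma$ shows that $\ord_EP(u)$ is at least the coefficient of $E$ in $D^+$. That coefficient is $\lfloor1+\lambda\ord_E(t)\rfloor>\lambda\ord_E(t)$.
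\end{proof}

\subsection{Moving the Radius and Bounding the Centre}

The next lemma says that the radius of a disc can be moved to an integer at a cost proportional to the distance.

\begin{lemma}\label{lem:radius}
Let $E$ be a component of $T$ with log discrepancy $0$, lying over a disc $(\beta,\rho)$ with $\beta\in\C[t,t^{-1}]$. Let $l\in\Z$, and suppose that $u=(x-\beta)/t^l$ is a morphism $Y\to\PP^1$. Then there is a vertical $E_i$ on which $u$ is nonconstant and for which
\[a_i/m_i\leq C\,|\rho-l|.\]
\end{lemma}
\begin{proof}
If $\rho=l$, we take $E_i=E$. Otherwise put $\lambda=C|\rho-l|$, and suppose that $u$ is constant on every irreducible component of $S_\lambda$. Then $u$ is constant on the connected component $S$ containing $E$.

Let $w=\ord_E/\ord_E(t)$. Put $u'=u$ if $\rho>l$, and $u'=1/u$ if $\rho<l$. Then $w(u')=|\rho-l|>0$. So $u'$ vanishes on $E$, hence on all of $S$, and it is therefore regular near $S$.

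Lemma \ref{lem:vanishing}(2) gives a monic $P$ of degree $C$ with $w(P(u'))>\lambda$. But by \eqref{eq:gauss}, $w(P(u'))$ is at most the value of the leading term, which is $Cw(u')=\lambda$. This is a contradiction.
\end{proof}

To use this lemma we need a centre $\beta$ that is defined after a bounded base change.

\begin{lemma}\label{lem:centre}
Some place lies over a disc $(\beta,\rho)$ with $\beta$ defined on $Z_{e_0}$, where $e_0\leq C$.
\end{lemma}
\begin{proof}
Among the discs over which some place lies, choose $(\beta,\rho)$ so that $\beta$ has as few terms as possible. Then every exponent in $\beta$ is less than $\rho$. Let $e_0$ be the least common denominator of these exponents.

Choose a multiple $e$ of $e_0$ such that a place over $(\beta,\rho)$ is defined on $Y_e$. The Galois group of $Z_e/Z$ preserves $x$ and all log discrepancies. The orbit of $\beta$ has exactly $e_0$ elements $\beta_1,\ldots,\beta_{e_0}$, and we obtain a place $G_k$ over each $(\beta_k,\rho)$.

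For $k\neq k'$, let $\gamma$ be the $t$-adic order of $\beta_k-\beta_{k'}$. It is one of the exponents in $\beta$, so $\gamma<\rho$. Put $u_{kk'}=(x-\beta_k)/t^\gamma$. Choose $Y_e$ so that all the $G_k$ appear on it and all the $u_{kk'}$ are morphisms.

The function $u_{kk'}$ is zero on $G_k$ and is a nonzero constant on $G_{k'}$. Suppose that $G_k$ and $G_{k'}$ lie in the same connected component of the set $S_0$ of the family $Y_e$. Then $u_{kk'}$ is nonconstant on some irreducible component of $S_0$. That component is a place lying over $(\beta_k,\gamma)$. Deleting the terms of $\beta_k$ with exponent at least $\gamma$ now gives a centre with fewer terms than $\beta$, contrary to our choice.

So the $G_k$ lie in distinct connected components of $S_0$, and $e_0\leq C$ by Lemma \ref{lem:vanishing}(1).
\end{proof}

\section{Approximate Places of Bounded Multiplicity}\label{sec:places}

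\begin{notation}\label{not:r}
We define
\begin{itemize}
\item $\mathfrak{r}_0(C,\eps)=C$,
\item $\mathfrak{r}_d(C,\eps)=2^dC^2\,\mathfrak{r}_{d-1}(C,\eps)^2/\eps$ for $d\geq1$,
\item $\mathfrak{t}_d(C,\eps)=2^{-d}\eps/\mathfrak{r}_d(C,\eps)$.
\end{itemize}
\end{notation}

\begin{theorem}\label{thm:main}
In a family of relative dimension $d$ bounded by $C$, there is a valuation $v$ on $Y$ with
\[0<v(t)\leq\mathfrak{r}_d(C,\eps)\qquad\text{and}\qquad a_\Delta(v)\leq(1-2^{-d})\eps.\]
\end{theorem}
\begin{proof}
We use induction on $d$. When $d=0$, the map $Y\to Z$ is finite, and its degree is at most $C$ by (F3). By (F1), some point over $0$ has log discrepancy $0$. Its multiplicity is at most $C$.

Let $d\geq1$. Put $R=\mathfrak{r}_{d-1}(C,\eps)$ and $Q=2^dCR/\eps$, so that $Q\geq1$. Take $(\beta,\rho)$ and $e_0\leq C$ from Lemma \ref{lem:centre}. By Dirichlet's approximation theorem, there are integers $e_1$ and $l$ with
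\[1\leq e_1\leq Q\qquad\text{and}\qquad|e_1e_0\rho-l|\leq1/Q.\]
Let $e=e_0e_1\leq CQ$. Choose $Y_e$ so that a place over $(\beta,\rho)$ appears on it and $u=(x_1-\beta)/s^l$ is a morphism.

From now on $T$, $E_i$, $a_i$ and $m_i$ refer to the family $Y_e$ with its parameter $s$. In terms of $s$, the radius of our disc is $e\rho$. Define
\[\theta=\min\{a_i/m_i: E_i\text{ is vertical and }u|_{E_i}\text{ is nonconstant}\}.\]
Lemma \ref{lem:radius} shows that this set is nonempty and that $0\leq\theta\leq C/Q$.

For a general $\xi\in\C$, put $Y'=u^{-1}(\xi)$ and $\Delta'=(\Delta_e+\theta T)|_{Y'}$.

\begin{claim}
With $\Delta'$, $H|_{Y'}$ and $x_2,\ldots,x_d$, the morphism $Y'\to Z_e$ is a family of relative dimension $d-1$ bounded by $C$.
\end{claim}
\begin{proof}
By generic smoothness, $Y'$ is smooth and meets every intersection of the $E_i$ transversally. After shrinking $Z_e$, every component of $Y'$ dominates $Z_e$.

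The vertical divisors on $Y'$ are the components of $E_i\cap Y'$, for those vertical $E_i$ on which $u$ is nonconstant. Each such intersection is nonempty because $E_i$ is projective. It has multiplicity $m_i$ and log discrepancy $a_i-\theta m_i$ with respect to $\Delta'$. These numbers are nonnegative and one of them is zero. The horizontal coefficients of $\Delta'$ are among those of $\Delta_e$. This gives (F1).

Since $Y'$ is a fibre of $u$, we have $K_{Y'}\sim K_{Y_e}|_{Y'}$. Nefness and base point freeness pass to $Y'$. So does bigness over $Z_e$: on the generic fibre a big divisor is an ample divisor plus an effective one, and no component of a general $Y'$ lies in the effective part. This gives (F2).

The fibre of $(f,x_2,\ldots,x_j)$ on $Y'$ over $(z,\xi_2,\ldots,\xi_j)$ is the fibre of $(f,x_1,\ldots,x_j)$ on $Y_e$ over
\[\bigl(z,\ \beta(z)+\xi s(z)^l,\ \xi_2,\ldots,\xi_j\bigr).\]
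As $\xi$ varies, these points fill a dense open subset of $Z_e\times(\PP^1)^j$. So for general $\xi$, the general fibres on $Y'$ are general fibres on $Y_e$. Rounding down commutes with restriction, by transversality. Hence (F3) is inherited.
\end{proof}

By induction there is a valuation $v'$ on $Y'$ with $0<v'(s)\leq R$ and $a_{\Delta'}(v')\leq(1-2^{1-d})\eps$.

\begin{claim}
There is a valuation $\tilde v$ on $Y_e$ with $\tilde v(s)=v'(s)$ and $a_{\Delta_e}(\tilde v)\leq a_{\Delta'}(v')+\theta v'(s)$.
\end{claim}
\begin{proof}
Let $\nu_i=v'(E_i|_{Y'})$. Then $v'(s)=\sum\nu_im_i$, and Fact \ref{fact:monomial} gives
\[a_{\Delta'}(v')\geq\sum\nu_i(a_i-\theta m_i).\]
The $E_i$ with $\nu_i>0$ all contain the centre of $v'$. By the same fact, there is a valuation $\tilde v$ on $Y_e$ with $\tilde v(E_i)=\nu_i$ and $a_{\Delta_e}(\tilde v)=\sum\nu_ia_i$.
\end{proof}

Let $v$ be the restriction of $\tilde v$ to $Y$. By Fact \ref{fact:cover},
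\[a_\Delta(v)=a_{\Delta_e}(\tilde v)\leq(1-2^{1-d})\eps+\frac{CR}{Q}=(1-2^{-d})\eps.\]
Finally, $0<v(t)=e\,v'(s)\leq CQR=\mathfrak{r}_d(C,\eps)$.
\end{proof}

\section{Bounds for Fibrations and Linear Systems}\label{sec:applications}

\subsection{Counting Sections}

We first verify (F3) when the general fibre has a projective model of bounded degree.

\begin{notation}\label{not:c}
$\mathfrak{c}(d,r,b)=r\max_{0\leq k\leq d}\binom{b+d}{k}$.
\end{notation}

\begin{lemma}\label{lem:count}
Let $f:Y\to Z$ and $\Delta$ be as in Definition \ref{def:family}, satisfying (F1), with $d\geq1$. Let $\varphi:Y\to\PP^N$ be a morphism, let $A=\varphi^*\OO(1)$, and let $b$ be a positive integer. Suppose that:
\begin{itemize}
\item $bA-(K_Y+\Delta)$ is nef and big over $Z$;
\item for general $z$, the map $\varphi$ sends the fibre $Y_z$ birationally onto a normal variety $F$ of degree at most $r$, and $\varphi_*(\Delta|_{Y_z})$ is effective.
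\end{itemize}
Then the conclusion of Theorem \ref{thm:main} holds with $C=\mathfrak{c}(d,r,b)$.
\end{lemma}
\begin{proof}
Choose general linear forms $s_0,\ldots,s_d$ on $\PP^N$, and put $x_j=s_j/s_0$. Let $Y^*\to Y$ be a log resolution on which all the ideals $(s_0,s_j)$ and $(s_0,\ldots,s_j)$ become invertible. Define $\Delta^*$ by pulling back $K_Y+\Delta$, and put $H=bA$. Log discrepancies are unchanged, (F1) and (F2) hold, and each $x_j$ is a morphism. It remains to check (F3).

For general $z$, the forms $s_0,\ldots,s_d$ define a finite map $F\to\PP^d$ of degree at most $r$. This gives generic finiteness and the case $j=d$.

Let $j<d$, and let $V$ be the fibre of $(f,x_1,\ldots,x_j)$ over a general point $(z,\xi_1,\ldots,\xi_j)$. It maps birationally onto the linear section
\[W=F\cap\{s_i=\xi_is_0\text{ for }1\leq i\leq j\},\]
which is normal by Bertini's theorem. We claim that the pushforward of $-\lfloor\Delta^*\rfloor|_V$ to $W$ is at most $j\divi(s_0)|_W$. For $j=0$ this is our hypothesis, so let $j\geq1$.

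Put $\Lambda=F\cap\{s_0=\cdots=s_j=0\}$. Since the forms are general, $\Lambda$ is reduced of codimension $j+1$. Near each generic point of $\Lambda$, the map $Y_z\to F$ is an isomorphism and $\Delta$ is zero. Let $F'\subseteq F\times\PP^j$ be the blow-up of $F$ along $\Lambda$. It is smooth in codimension one, so $Y^*_z\to F'$ is an isomorphism outside a closed subset of $F'$ of codimension at least two.

A prime divisor on $F'$ is either the strict transform of a divisor on $F$ or a component of $\Lambda\times\PP^j$. Its coefficient in $\Delta^*$ is nonnegative in the first case and is $-j$ in the second. The general fibre $W$ of $F'\to\PP^j$ meets the excluded subset in codimension at least two, and it meets $\Lambda\times\PP^j$ in $\divi(s_0)|_W$. This proves the claim.

Since $W$ is normal, the claim gives
\[h^0\bigl(V,(H-\lfloor\Delta^*\rfloor)|_V\bigr)\leq h^0\bigl(W,\OO_W(b+j)\bigr).\]
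A reduced projective scheme of pure dimension $k$ and degree at most $r$ has $h^0(\OO(n))\leq r\binom{n+k}{k}$ for $n\geq0$. This follows by induction on $k$ and $n$ from the restriction sequence of a general hyperplane. Taking $k=d-j$ and $n=b+j$ bounds the right side above by $r\binom{b+d}{d-j}$.
\end{proof}

\subsection{Singularities on the Base of a Fibration}

Let $f:X\to Z$ be a contraction, that is, a projective morphism of normal quasi-projective varieties with $f_*\OO_X=\OO_Z$. Here $Z$ may have any positive dimension. Let $(X,B)$ be klt with $K_X+B\sim_\R0$ over $Z$.

Let $D$ be a prime divisor on a resolution $Z'$ of $Z$. Choose a resolution $Y$ of $X$ admitting a morphism $g:Y\to Z'$ over $Z$, and let $K_Y+\Delta_0$ be the pullback of $K_X+B$. We define $\delta(D)$ to be the largest $\delta$ such that $(Y,\Delta_0+\delta g^*D)$ has nonnegative log discrepancies over the generic point of $D$. It does not depend on these choices.

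\begin{theorem}\label{thm:fibration}
Suppose that $f$ has relative dimension $d\geq1$ and that $(X,B)$ is $\eps$-lc. Suppose also that some divisor on $X$ is very ample over a dense open subset of $Z$, with degree at most $r$ on the general fibre. Then for every prime divisor $D$ over $Z$,
\[\delta(D)\geq\mathfrak{t}_d\bigl(\mathfrak{c}(d,r,1),\eps\bigr).\]
\end{theorem}
\begin{proof}
Sections of the given divisor define a rational map $X\dashrightarrow\PP^N$ that embeds the general fibre with degree at most $r$. Choose $Y$ so that this map becomes a morphism $\varphi$ and so that $\Supp\Delta_0\cup\Supp g^*D$ has simple normal crossings. Every coefficient of $\Delta_0$ is at most $1-\eps$.

Cut $Z'$ by general very ample divisors down to a curve, and let $0$ be a point where this curve meets $D$. Restrict everything to a neighbourhood of $0$ in the curve. By Bertini's theorem, this preserves smoothness, simple normal crossings and the bound on the coefficients. The components of $g^*D$ that survive are those dominating $D$, so $\delta=\delta(D)$ is also preserved. We may therefore assume that $Z'$ is a curve and $g^*D=T$.

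The divisor $\Delta=\Delta_0+\delta T$ satisfies (F1). Since $K_Y+\Delta$ is numerically trivial over $Z'$, the divisor $\varphi^*\OO(1)-(K_Y+\Delta)$ is nef and big over $Z'$. The general fibre of $f$ is normal, and $B$ restricts to an effective divisor on it. So Lemma \ref{lem:count} applies with $b=1$.

Put $C=\mathfrak{c}(d,r,1)$, and let $v$ be the resulting valuation. Fact \ref{fact:monomial} gives $a_{\Delta_0}(v)\geq\eps$. Therefore
\[\eps\leq a_{\Delta_0}(v)=a_\Delta(v)+\delta v(t)\leq(1-2^{-d})\eps+\delta\,\mathfrak{r}_d(C,\eps),\]
which says that $\delta\geq\mathfrak{t}_d(C,\eps)$.
\end{proof}

In particular, over a codimension one point of $Z$, every component of the fibre of $f$ has multiplicity at most $1/\mathfrak{t}_d(\mathfrak{c}(d,r,1),\eps)$.

\begin{remark}\label{rem:fano}
Suppose that $-K_X$ is big over $Z$, as in the conjecture of McKernan and Shokurov. By \cite{BCHM} we may pass to the anticanonical model over $Z$, which does not change $\delta(D)$. The general fibre is then an $\eps$-lc Fano variety. By the BAB theorem \cite{Bir21}, a bounded multiple of its anticanonical divisor is very ample of bounded degree. So Theorem \ref{thm:fibration} gives a short deduction of Birkar's theorem \cite{Bir23} for Fano type fibrations from BAB. The only constant in this deduction that is not explicit is the degree supplied by BAB.
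\end{remark}

\subsection{Thresholds of Linear Systems}

To obtain (F2) on a singular variety, we need an upper bound for $K_X+B$ in the nef order.

\begin{lemma}\label{lem:nef}
Let $(X,B)$ be a projective klt pair of dimension $d\geq1$. Let $A$ be very ample with $A^d\leq r$ and $B\cdot A^{d-1}\leq r$. Then $(dr^2-2d)A-(K_X+B)$ is nef.
\end{lemma}
\begin{proof}
The divisor $L=K_X+B+2dA$ is nef by Fact \ref{fact:cone}. Let $r_0=A^d$. A general curve section of $X$ is smooth of degree $r_0$, so its genus $g$ satisfies $2g-2\leq r_0(r_0-3)$. By adjunction, $K_X\cdot A^{d-1}=2g-2-(d-1)r_0$. Hence
\[L\cdot A^{d-1}\leq r_0^2+(d-2)r_0+r\leq dr^2.\]

Let $\pi:X\to\PP^d$ be a finite linear projection, and let $\Gamma\subseteq X$ be an irreducible curve. By Fact \ref{fact:pullback}, the class $\deg\pi(\Gamma)\cdot A^{d-1}$ is represented by an effective $1$-cycle containing $\Gamma$ with coefficient at least $1$. Since $L$ is nef,
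\[L\cdot\Gamma\leq\deg\pi(\Gamma)\,(L\cdot A^{d-1})\leq dr^2\,(A\cdot\Gamma).\]
So $dr^2A-L$ is nef.
\end{proof}

\begin{theorem}\label{thm:linear}
Let $(X,B)$ be a projective $\eps$-lc pair of dimension $d\geq1$. Let $A$ be very ample with $A^d\leq r$ and $B\cdot A^{d-1}\leq r$. Put $C=\mathfrak{c}(d,r,dr^2)$. Then $(X,B+\mathfrak{t}_d(C,\eps)M)$ is lc for every effective $M\sim_\R A$.
\end{theorem}
\begin{proof}
Write $M=A+\sum c_i\divi(h_i)$ with $c_i\in\R$. The tuples $(c_i)$ giving effective divisors form a rational polyhedron, and log canonicity is a closed condition on them. So we may assume that $M\sim_\Q A$.

Let $\tau$ be the log canonical threshold of $M$ with respect to $(X,B)$. Suppose that $\tau<\mathfrak{t}_d(C,\eps)$. In particular $0<\tau<2^{-d}$.

Take a log resolution $\widetilde X$ of $(X,B+M)$, with simple normal crossing divisor $\sum G_j$. Let $\alpha_j\geq\eps$ be the log discrepancy of $G_j$ with respect to $(X,B)$, and let $\mu_j\in\Q_{\geq0}$ be its coefficient in the pullback of $M$. Then $\alpha_j\geq\tau\mu_j$ for all $j$, with equality for some $j$.

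We build a family over $Z=\mathbb{A}^1$. Choose $k\geq1$ so that $kM$ is Cartier and $kM\sim kA$. On $X\times Z$ consider the ideal
\[\mathfrak{a}=\OO(-kM)+(t^k).\]
Let $Y\to\widetilde X\times Z$ be a log resolution on which $\mathfrak{a}\OO_Y=\OO_Y(-kG)$ is invertible. The $\Q$-divisor $G$ is vertical, and $v(G)=\min\{v(M),v(t)\}$ for every valuation $v$. Let $K_Y+\Delta_0$ be the pullback of $K_{X\times Z}+B\times Z$, and put
\[\Delta=\Delta_0+G+\tau T.\]

Let $v$ be a valuation on $Y$, and put $\nu_j=v(G_j\times Z)$, so that $v(M)=\sum\nu_j\mu_j$. Applying Fact \ref{fact:monomial} on $\widetilde X\times Z$ gives
\begin{equation}\label{eq:product}
a_\Delta(v)\geq\sum_j\nu_j\alpha_j+(1-\tau)v(t)-\min\{v(M),v(t)\}.
\end{equation}

\begin{claim}
The hypotheses of Lemma \ref{lem:count} hold with $b=dr^2$.
\end{claim}
\begin{proof}
The right side of \eqref{eq:product} is at least
\[\tau v(M)+(1-\tau)v(t)-\min\{v(M),v(t)\}\geq0.\]
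Choose $j$ with $\alpha_j=\tau\mu_j$. The monomial valuation along $G_j\times Z$ and $t=0$, with integer weights in the ratio $1:\mu_j$, has $a_\Delta(v)=0$. The horizontal coefficients of $\Delta$ are at most $1-\eps$. These observations give (F1).

The sheaf $\mathfrak{a}\otimes\OO(kA)$ is globally generated, so $A-G$ is nef over $Z$. Over $Z$ we have
\[dr^2A-(K_Y+\Delta)\equiv\bigl[(dr^2-2d)A-(K_X+B)\bigr]+[A-G]+(2d-1)A.\]
This is nef and big over $Z$, by Lemma \ref{lem:nef}. Finally, $A$ maps the general fibre birationally onto $X$, and the restriction of $\Delta$ pushes forward to $B$.
\end{proof}

We obtain a valuation $v$ with $1\leq v(t)\leq\mathfrak{r}_d(C,\eps)$ and $a_\Delta(v)\leq(1-2^{-d})\eps$.

If every $\nu_j$ were zero, then \eqref{eq:product} would give $a_\Delta(v)\geq1-\tau>1-2^{-d}$, which is impossible. So some $\nu_j$ is at least $1$, and \eqref{eq:product} gives
\[(1-2^{-d})\eps\geq a_\Delta(v)\geq\eps-\tau v(t).\]
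Hence $\tau\geq2^{-d}\eps/\mathfrak{r}_d(C,\eps)=\mathfrak{t}_d(C,\eps)$, a contradiction.
\end{proof}

\section{The Size of the Bounds}\label{sec:size}

\subsection{Closed Forms}

\begin{lemma}\label{lem:closed}
For all $d\geq0$,
\[\mathfrak{r}_d(C,\eps)=\frac{\eps}{2^{d+2}C^2}\left(\frac{4C^3}{\eps}\right)^{2^d}\qquad\text{and}\qquad\mathfrak{t}_d(C,\eps)=4C^2\left(\frac{\eps}{4C^3}\right)^{2^d}.\]
\end{lemma}
\begin{proof}
For $d=0$ the first formula gives $C$. If it holds for $d-1$, then
\[\mathfrak{r}_d(C,\eps)=\frac{2^dC^2}{\eps}\cdot\frac{\eps^2}{2^{2d+2}C^4}\left(\frac{4C^3}{\eps}\right)^{2^d},\]
which is the formula for $d$. The second formula follows from the first.
\end{proof}

\begin{cor}\label{cor:explicit}
For $d\geq1$,
\[\mathfrak{t}_d\bigl(\mathfrak{c}(d,r,1),\eps\bigr)\geq\left(\frac{\eps}{2^{3d+2}r^3}\right)^{2^d}\quad\text{and}\quad\mathfrak{t}_d\bigl(\mathfrak{c}(d,r,dr^2),\eps\bigr)\geq\left(\frac{\eps}{(2dr)^{6d+3}}\right)^{2^d}.\]
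\end{cor}
\begin{proof}
Lemma \ref{lem:closed} gives $\mathfrak{t}_d(C,\eps)\geq(\eps/4C^3)^{2^d}$. In the first case $C\leq2^dr$. In the second case $C\leq r(dr^2+d)^d\leq(2d)^dr^{2d+1}$, so $4C^3\leq(2dr)^{6d+3}$.
\end{proof}

Together with Theorems \ref{thm:fibration} and \ref{thm:linear}, this proves the two statements in the introduction.

\subsection{A Limit on the Exponent}

\begin{example}\label{ex}
Let $k\geq2$ and $N=k^{d+1}-1$. In $\Z\times\Z^d$, consider the fan whose maximal cones are spanned by $(N,k,k^2,\ldots,k^d)$ and one vector from each pair $\pm e_1,\ldots,\pm e_d$. The first coordinate defines a toric fibration $X\to\mathbb{A}^1$. Its general fibre is $(\PP^1)^d$, which has degree $r=d!$ in the Segre embedding. Its central fibre has multiplicity $N$, and $-K_X$ is relatively ample.

A nonzero lattice point $(m,\nu)$ with $m\geq0$ has log discrepancy
\[\frac{m}{N}+\sum_{i=1}^d\left|\nu_i-\frac{mk^i}{N}\right|.\]
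This is at least $1$ if $m=0$ or $m\geq N$. Otherwise it is at least $\eta=\max_{0\leq i\leq d}\|mk^i/N\|>0$, where $\|\cdot\|$ is the distance to $\Z$. Multiplication by $k$ permutes the numbers $mk^i/N$ modulo $\Z$. If $\eta<1/(k+1)$, it would send one of them to distance $\min\{k\eta,1-k\eta\}>\eta$ from $\Z$, which is impossible. So $X$ is $\eps$-lc for $\eps=1/(k+1)$.

Let $B$ be $1/n$ times a general member of $|-nK_X|$, for $n$ large and divisible. Then $(X,B)$ is $\eps$-lc and $K_X+B\sim_\Q0$. However, $\delta(0)\leq1/N$, and $1/N$ is asymptotic to $\eps^{d+1}$ as $k\to\infty$.
\end{example}

So for fixed $d$ and $r\geq d!$, the best exponent of $\eps$ in Theorem \ref{thm:fibration} lies between $d+1$ and $2^d$. These agree when $d=1$. We do not know the correct exponent for $d\geq2$.

\appendix

\section{Standard Results}\label{app}

\begin{fact}[\cite{KM}, \S2.3; \cite{JM}, \S5]\label{fact:monomial}
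Let $\sum E_i$ be a simple normal crossing divisor on a smooth variety, containing $\Supp\Delta$. Let $a_i=a_\Delta(\ord_{E_i})$. Every valuation $v$ satisfies $a_\Delta(v)\geq\sum v(E_i)a_i$.

Conversely, let $\nu_i$ be nonnegative integers, not all zero, such that the $E_i$ with $\nu_i>0$ have a common point. Then there is a monomial valuation $v$ with $v(E_i)=\nu_i$ and $a_\Delta(v)=\sum\nu_ia_i$.
\end{fact}

\begin{fact}[\cite{KM}, proof of Proposition 5.20]\label{fact:cover}
Let $g:Y'\to Y$ be proper, surjective and generically finite, and let $K_{Y'}+\Delta'=g^*(K_Y+\Delta)$. The restriction $v$ of a valuation $v'$ on $Y'$ is a valuation on $Y$, and $a_{\Delta'}(v')=a_\Delta(v)$. Every valuation on $Y$ has a positive multiple that arises in this way.
\end{fact}

\begin{fact}[\cite{Ber}, \S1.4.4, with Puiseux's theorem]\label{fact:disc}
Let $K_\infty=\bigcup_e\C(Z_e)$, with its $t$-adic valuation. Let $w$ be a real-valued extension to $K_\infty(x)$ whose residue field is transcendental over $\C$. Then there are a finite sum $\beta$ of terms $c\,t^\gamma$, with $\gamma\in\Q$, and a $\rho\in\Q$, such that $(x-\beta)/t^\rho$ has value $0$ and transcendental residue.
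\end{fact}

\begin{fact}[Kawamata--Viehweg vanishing; \cite{Fuj}, Chapter 3]\label{fact:KV}
Let $f:Y\to Z$ be projective with $Y$ smooth. Let $\Theta$ be an $\R$-divisor with simple normal crossing support, and let $H$ be a Cartier divisor. If $H-(K_Y+\Theta)$ is nef and big over $Z$, then $R^if_*\OO_Y(H-\lfloor\Theta\rfloor)=0$ for all $i>0$.
\end{fact}

\begin{fact}[Cone theorem and lengths of extremal rays; \cite{Kaw}, \cite{BCHM}, \S3.8]\label{fact:cone}
If $(X,B)$ is a projective klt pair of dimension $d$ and $A$ is an ample Cartier divisor, then $K_X+B+2dA$ is nef.
\end{fact}

\begin{fact}[\cite{Ful}, Proposition 7.1 and \S8.1]\label{fact:pullback}
Let $\pi:X\to\PP^d$ be a finite surjective morphism from a variety, and let $\Gamma'\subseteq\PP^d$ be an irreducible curve. The class $\deg\Gamma'\cdot c_1(\pi^*\OO(1))^{d-1}\cap[X]$ is represented by a $1$-cycle supported on $\pi^{-1}(\Gamma')$, in which every component of $\pi^{-1}(\Gamma')$ has a positive integer coefficient.
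\end{fact}

\end{document}
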